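\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\bb}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\epsi}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\title{Surfaces with $K^2<6\chi$ and their self-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a smooth complex surface with ample canonical class, whose rational curves of self-intersection $0$, $-1$ or $-2$ have smooth branches. We show that, if $K_S^2\le(6-\epsi)\chi(S)$, then $S$ has a self-correspondence other than the diagonal whose degree is bounded in terms of $\epsi$ only. The constant $6$ is optimal. Nothing is assumed on the fundamental group, on the canonical map, or on the number and position of the curves of low degree.

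The proof rests on a study of the map from pluricanonical forms to their jets of high order. Its main ingredient is a lower bound for the Euler characteristic of the cokernel, which holds also when the support of the cokernel cannot be contracted.
\end{abstract}
\maketitle

\section{Introduction}

When the ratio $K^2/\chi$ of a minimal surface of general type is small, one expects to find a geometric reason for it. In the range $K^2<3\chi$ the reason is known: apart from a bounded family, the surface has a canonical involution or a pencil of low genus. Applied to \'etale covers, this principle gives a detailed description of the algebraic fundamental group (\cite{horikawa}, \cite{reid1}, \cite{xiao}, \cite{mp}, \cite{cmp}). Reid \cite{reid2} conjectured that pencils of bounded genus exist whenever $K^2\le(4-\epsi)\chi$.

Beyond the line $K^2=4\chi$ pencils do not suffice, because every surface has double covers with $K^2/\chi$ arbitrarily close to $4$. In this region the available results concern mostly surfaces of maximal Albanese dimension. These satisfy $K^2\ge4\chi$ by Pardini's theorem \cite{pardini}, and stronger inequalities under assumptions on the degree of the Albanese map (\cite{luzuo}, \cite{bps}; for the birational case see also \cite{severi}).

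Involutions, pencils of low genus and maps of low degree all give rise to self-correspondences of low degree. By a {\em correspondence of degree $\le d$} on a surface $S$ we mean a nonempty reduced surface $Z\subset S\times S$, not containing the diagonal, such that every component dominates both factors and both projections of $Z$ have degree $\le d$. We show that such correspondences exist up to the line $K^2=6\chi$, that is $c_1^2=c_2$, for the surfaces satisfying:
\begin{itemize}
\item[$(*)$] $K_S$ is ample, and every rational curve $C\subset S$ with $-2\le C^2\le0$ has only smooth branches.
\end{itemize}

\begin{thm}\label{main}
For every $\epsi>0$ there is an integer $d$ with the following property. Every smooth projective surface $S$ that satisfies $(*)$ and $K_S^2\le(6-\epsi)\chi(S)$ has a correspondence of degree $\le d$.
\end{thm}

The construction is intrinsic, hence it is compatible with free group actions:

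\begin{thm}\label{main2}
For every $\epsi>0$ there is an integer $d$ with the following property. Let $S$ be a surface with $K_S$ ample and $K_S^2\le(6-\epsi)\chi(S)$, all of whose rational curves have smooth branches. Let $X\to S$ be an \'etale Galois cover with group $G$ of order $>d$. Then one of the following holds:
\begin{enumerate}
\item $X$ has a $G$-invariant fibration in curves of genus $\le d$;
\item $G$ has a nontrivial conjugacy class with at most $d$ elements;
\item there are a surface $Y$ and two distinct dominant morphisms $Y\to S$ of degree $\le d$ along which the pull backs of $X$ are isomorphic $G$-covers.
\end{enumerate}
\end{thm}

Theorem \ref{main} fails if the inequality is weakened to $K_S^2<6\chi(S)$. Indeed, a very general surface of degree $e\ge6$ in $\pp^3$ satisfies $(*)$ and has $K^2-6\chi=e(5-2e)<0$, while by Lazarsfeld and Martin \cite[Theorem B]{lmartin} it has no correspondence of degree $<e-2$.

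The result has two limitations. We do not know whether $(*)$ can be replaced by minimality. Also, we do not prove that the correspondence comes from a map or from a pencil, so Theorem \ref{main} does not contain Reid's conjecture.

\medskip

Here is an outline of the argument. Evaluate the sections of $mK_S$ on jets of order $k$, with $k/m$ large. The Euler characteristic of the bundle of jets has leading term $(c_1^2-c_2)k^4/24$. So, to show that $c_1^2-c_2$ is almost nonnegative, we have to bound $h^2$ of the kernel from above and $\chi$ of the cokernel from below.

The kernel is treated in \S\ref{sec:ker}, assuming that $S$ has no correspondence of low degree. We use sections on $S\times S$ vanishing along the diagonal, a device familiar from \cite{ekl}, together with a Wronskian and Bogomolov's theorem on subsheaves of $\Omega^1_S$.

The cokernel is treated in \S\ref{sec:coker}. It is supported on the curves of low degree. The difficulty is that there may be a great many of these, and their union may support a big divisor, so that it cannot be contracted. We filter the cokernel in a different order at each point where the curves meet, and use Okounkov bodies to separate the contributions of the curves. Differentiation in the normal direction then shows that a rational curve contributes nonnegatively, on average over $k$, as soon as its conormal bundle has degree $\ge3$. This is the only use of the second part of $(*)$.

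The two estimates are combined in \S\ref{sec:proof}.

\bigskip

{\bf Notation and conventions.} The ground field is $\C$. The letter $S$ denotes a smooth projective surface with ample canonical class $K$, cotangent bundle $\Omega$ and tangent bundle $\Theta$. We set $\mathcal F(m):=\mathcal F\otimes\OO_S(mK)$ and $V_m:=H^0(mK)$; thus $\Theta\cong\Omega(-1)$. Curves are reduced and irreducible, and the {\em degree} of a curve $C$ is $KC$. A constant written $c(t)$ depends only on $t$, and not on $S$. Unless otherwise stated, the symbols $O(\cdot)$, $o(\cdot)$ refer to $m\to\infty$ with $S$ fixed, and they are uniform in the other indices.

\section{Preliminaries}

\subsection{Curves of low degree}
Recall that $5K$ is very ample and that $K^2<\dim V_m\le5m^2K^2$ for $m\ge2$ (see \cite[Chapter VII]{bhpv}). By \cite{el}, if $A$ is very ample then $K+4A$ embeds $S$ as a scheme-theoretic intersection of quadrics. In particular this holds for $21K$. Intersections of quadrics in a fixed projective space form a bounded family, hence:
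\begin{itemize}
\item[(Q)] over any extension of $\C$, let $B$ be the intersection of the $21$-canonical model of $S$ with a linear space of dimension $<r$. Then the number and the degrees of the geometric components of $B$, and the nilpotency index of the nilradical of $\OO_B$, are at most $c(r)$.
\end{itemize}

We say that $S$ is {\em $b$-general} if $K^2>2b^2$, there are only finitely many curves of degree $\le b$ on $S$, and there is no $\Aut(S)$-invariant correspondence of degree $\le b$.

\begin{lem}\label{pencil}
If $K^2>2b^2$ and $S$ has infinitely many curves of degree $\le b$, then $S$ has a unique fibration with fibres of degree $\le b$.
\end{lem}
\begin{proof}
Some curve $C$ of degree $\le b$ moves in an algebraic family. The index theorem gives $C^2=0$, so the curves of the family are disjoint and define a fibration. For two distinct such fibrations we would have $(C+C')^2\ge2$, hence $K^2\le2b^2$.
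\end{proof}

The next lemma is the usual relation between Seshadri constants and jets (cf. \cite{demailly}).

\begin{lem}\label{jets}
Let $\lambda\ge1$, assume $K^2\ge2\lambda^2$, and let $x\in S$ lie on no curve of degree $\le8\lambda^2$.
\begin{enumerate}
\item If $(m-1)\lambda\ge k+1$, then $V_m\to\OO_S(m)\otimes\OO_S/\mm_x^k$ is surjective.
\item If $10\lambda\ge k+1$, then $x$ is the only common zero of the sections of $21K$ that vanish to order $k$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a curve $C$ has multiplicity $\mu$ at $x$ and $KC<\lambda\mu$. By adjunction and the index theorem, $\mu(\mu-1)\le C^2+KC+2\le\mu^2/2+\lambda\mu+2$. Hence $\mu\le8\lambda$ and $KC\le8\lambda^2$, a contradiction. So $K-\lambda E_x$ is nef and big on the blow up at $x$. Moreover $5K-E_y$ is nef for every $y$. Both statements now follow from the Kawamata--Viehweg vanishing theorem.
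\end{proof}

\begin{lem}\label{config}
Given $n$ and $\beta$, the following hold if $K^2\ge c(n,\beta)$.
\begin{enumerate}
\item Any $n$ curves of degree $\le\beta$ have negative semidefinite intersection matrix.
\item A curve of degree $\le\beta$ meets at most $(\beta+2)^2$ other such curves.
\end{enumerate}
\end{lem}
\begin{proof}
For distinct curves of degree $\le\beta$, adjunction and the index theorem give $-\beta-2\le C^2\le0$ and $CC'\le\beta+2$. So finitely many matrices occur. If one of them is not negative semidefinite, there is a divisor with positive square and degree bounded in terms of $n,\beta$, and this bounds $K^2$. For (ii), if $C$ meets $(\beta+2)^2+1$ curves $C_i$, then $(\beta+2)C+\sum C_i$ has positive square.
\end{proof}

\begin{lem}\label{conditions}
Let $C\subset S$ be a curve.
\begin{enumerate}
\item Vanishing to order $s$ along $C$ imposes at most $6s^2KC$ conditions on $V_5$.
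\item If the restriction of $V_{21}$ to $C$ has dimension $r\le K^2$, then $KC\le r$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) One has $h^0(C,5K-aC)\le(5+3a)KC+1$; sum over $0\le a<s$.

(ii) The restriction of $V_2$ to $C$ has dimension $\le r$, so some bicanonical divisor contains $C$. Dividing it by the multiplicity of $C$ and pulling back to a log resolution $\pi\colon S'\to S$, we get a $\Q$-divisor $C'+R$, where $C'$ is the strict transform of $C$ and $R\ge0$ does not contain $C'$. By Kawamata--Viehweg vanishing, the subspace $H^0(K_{S'}+20\pi^*K-\lfloor R\rfloor)$ of $V_{21}$ surjects onto the sections of a line bundle on $C'$ of degree $\ge2g(C')-2+18KC$.
\end{proof}

\subsection{The jet sequence}
Let $p_1,p_2\colon S\times S\to S$ be the projections and let $\I$ be the ideal of the diagonal. The functor
$$P_k(\mathcal F):=p_{1*}(p_2^*\mathcal F\otimes\OO/\I^k)$$
of jets of order $<k$ is exact. The bundle $P_{m,k}:=P_k(\OO_S(m))$ has a filtration with quotients $S^j\Omega(m)$, $0\le j<k$. Therefore
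\begin{equation}\label{c1}
c_1(P_{m,k})=\Big(\frac{k^3-k}6+\frac{mk(k+1)}2\Big)K,
\end{equation}
and for $k=O(m)$ the Riemann--Roch theorem gives
\begin{equation}\label{RR}
\chi(P_{m,k}(m))=\frac{k^4}{24}(K^2-c_2(S))+\Big(\frac{mk^3}3+m^2k^2\Big)K^2+O(m^3).
\end{equation}
We define $M_{m,k}$ and $T_{m,k}$ by the exact sequence
$$0\to M_{m,k}\to V_m\otimes\OO_S\to P_{m,k}\to T_{m,k}\to0,$$
and we let $Q_{m,k}$ be the image of the middle map. In all the cases we consider, $T_{m,k}$ is a torsion sheaf by Lemma \ref{jets}. Then $c_1(P_{m,k})$ is the sum of the effective classes $c_1(Q_{m,k})$ and $c_1(T_{m,k})$.

Let $F:=\C(S)$ and let $S_F$ be the generic fibre of $p_1$. The diagonal gives a point $\xi\in S_F$, and the generic fibre of $M_{m,k}$ is $H^0(S_F,\mm_\xi^k(m))$. A subspace of $H^0(M_{21,l}(a))$ generates an ideal of $\OO_{S_F}$, which we call its {\em base ideal}. We use two such spaces.

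The first one is $\Sigma_l:=H^0(M_{21,l}(21))$. It consists of the elements of $V_{21}\otimes V_{21}$ that vanish to order $l$ along the diagonal. Since $\Theta(11)=\Omega(10)$ is globally generated, $\Omega$ embeds in $\OO_S(11)^{\oplus2}$. Hence
\begin{equation}\label{codim}
\operatorname{codim}\Sigma_l\le\sum_{j<l}h^0(S^j\Omega(42))\le c(l)K^2.
\end{equation}
In particular $\Sigma_l\ne0$ if $K^2$ is large with respect to $l$.

The second one is $\Sigma'_l:=H^0(M_{21,l}\otimes\det P_{21,l})$. Assume that $S$ is $b$-general, with $b$ large with respect to $l$. By Cramer's rule, $\Sigma_l'$ spans the generic fibre of $M_{21,l}$. So, by Lemma \ref{jets}, its base ideal is $\mm_\xi^l$.

\begin{lem}\label{thickness}
Fix an integer $t\ge1$ and let $S$ be $b$-general, with $b\ge c(t)$. There is an effective divisor $H$ such that $\OO_S(-mH)$ annihilates $T_{m,k}$ for $m\gg0$ and $k\le tm$.
\end{lem}
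\begin{proof}
Set $l=420t$ and $n=\lceil m/420\rceil$. The ideal $\mathfrak a\subset\I^l$ generated by $\Sigma'_l$ on $S\times S$ equals $\I^l$ on $S_F$. Hence it contains $\I^l\cdot p_1^*\OO_S(-H)$ for some $H$. On the blow up of $\mathfrak a$, the line bundle $\mathfrak a\cdot p_2^*\OO_S(420)$ is ample over the first factor. By Serre vanishing, $R^1p_{1*}(\mathfrak a^n\otimes p_2^*\OO_S(m))=0$ for $m\gg0$. So the sheaf $T_{m,nl}=R^1p_{1*}(\I^{nl}\otimes p_2^*\OO_S(m))$ embeds in $R^1p_{1*}(\I^{nl}/\mathfrak a^n\otimes p_2^*\OO_S(m))$, which is annihilated by $\OO_S(-nH)$. Finally, $T_{m,k}$ is a quotient of $T_{m,nl}$.
\end{proof}

\subsection{Okounkov bodies}\label{ssec:ok}
Let $C\subset S$ be a curve, let $\nu\colon\tilde C\to C$ be its normalization and let $q\in\tilde C$. Denote by $W_{m,a}$ the image of $H^0(mK-aC)$ in $H^0(\tilde C,\nu^*(mK-aC))$. The closure of the set of points $(a/m,\ord_q(v)/m)$, for $0\ne v\in W_{m,a}$, is a convex body
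$$\Delta_q=\{(s,u)\mid 0\le s\le s_C,\ u_q^-(s)\le u\le u_q^+(s)\},$$
where $s_C:=\sup\{s\mid K-sC\text{ is big}\}$. It contains the origin.

The triples $(m,a,\ord_qv)$ form a semigroup that generates $\mathbb Z^3$. By the approximation theorem of Kaveh and Khovanskii \cite[\S1.1]{kk}, this semigroup contains all the sufficiently large lattice points of any closed cone in the interior of its cone. Hence there is $\delta=o(m)$ such that:
\begin{itemize}
\item[(O1)] for $\delta\le a\le ms_C/2$ one has $W_{m,a}\ne0$, and each integer between $mu_q^-(a/m)+\delta$ and $mu_q^+(a/m)-\delta$ is the order at $q$ of an element of $W_{m,a}$.
\end{itemize}
For $0\le s<s_C$, let $\Pi_s$ be the positive part of the Zariski decomposition of $K-sC$, and set $\ell_C(s):=\Pi_sC$. Since $K$ is ample, $C$ is not in the negative part. By \cite[Theorem 6.4]{lm}:
\begin{itemize}
\item[(O2)] for general $q$ one has $\ell_C=u_q^+-u_q^-$. In particular $\ell_C$ is concave and nonnegative, and $\Pi_s^2=K^2-2\int_0^s\ell_C$.
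\end{itemize}

\section{The kernel of the jet map}\label{sec:ker}

In this section we fix an integer $t\ge3$ and we set $l:=420t$.

\subsection{Leading forms}
Let $\Gr_{m,j}:=M_{m,j}/M_{m,j+1}\subset S^j\Omega(m)$. Multiplication of sections gives $\Gr_{m,j}\cdot\Gr_{m',j'}\subset\Gr_{m+m',j+j'}$.

A local vector field $\partial$, acting on the first factor of $S\times S$, preserves $V_m\otimes\OO_S$ and maps $\I^j$ to $\I^{j-1}$. On leading forms it induces, up to sign, the contraction with $\partial$. Hence contraction maps $\Gr_{m,j}$ to $\Gr_{m,j-1}$.

\begin{lem}\label{wronskian}
Assume that $T_{21,n}$ is a torsion sheaf, and set $p=(n^3-n)/6$ and $w=21n(n+1)/2$. Then there is $0\ne\vartheta\in V_{p+w}$ such that, outside a finite set,
$$\vartheta\cdot S^p\Omega(w)\subset\Gr_{w,p}(p+w).$$
\end{lem}
\begin{proof}
Let $\vartheta$ be a nonzero maximal minor of $V_{21}\otimes\OO_S\to P_{21,n}$. It lies in $V_{p+w}$ by \eqref{c1}. We work in the local ring of a curve, with a basis $X,Y$ of $\Omega$.

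For $i<n$, let $f_0,\dots,f_i$ be a basis of $\Gr_{21,i}$ and let $d_i$ be the determinant of the coefficients of these binary forms. Then $\prod d_i$ divides $\vartheta$. The Wronskian $\det(\partial^af_b/\partial X^a)$ is a nonzero constant times $d_iY^{i(i+1)/2}$, and its entries are leading forms. Taking the product over $i$, we get $\vartheta Y^p\in\Gr_{w,p}$. The same holds with $Y$ replaced by $Y+zX$, $z\in\C$, and the $p$-th powers of these forms generate $S^p\Omega$.
\end{proof}

\begin{prop}\label{vanishing}
Let $\Sigma\subset H^0(M_{21,l}(a))$, $a>0$, be a subspace whose base ideal $\bb$ satisfies $\mm_\xi^c\subset\bb_\xi$. Assume that $S$ is $b$-general, with $b$ large with respect to $c$. For $m\gg0$, set $n=\lceil m/400\rceil$ and consider:
\begin{itemize}
\item integers $k\le tm$, $m/2\le m'\le m$ and $e\ge an+m/2$;
\item a section $g\in V_{m-m'}$ that belongs to $\bb^n$ on $S_F\setminus\{\xi\}$.
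\end{itemize}
Then every homomorphism $\varphi\colon M_{m,k}\to\OO_S(-e)$ vanishes on $gM_{m',k}$.
\end{prop}

\begin{proof}
Suppose that $\varphi(gM_{m',k})\ne0$. We reach a contradiction in three steps.

\medskip
\underline{Step 1:} {\em There is a nonzero map $\psi\colon\Gr_{m',j}\to\OO_S(-e)$ with $j\le cm$.}

Set $n_0=\lceil m/420\rceil$, so that $n_0l\ge k$. The elements of $\Sigma^{n_0}V_{m-21n_0}$ are global sections of $M_{m,k}(an_0)$. They are killed by $\varphi$, because $an_0<e$.

By Serre's theorem on the blow up of $\bb$, the module $\bigoplus_{i,h\ge0}H^0(S_F,\bb^i(21i+h))$ is finitely generated over the $F$-algebra generated by $\Sigma$ and the canonical ring. Since $n-n_0\to\infty$, for $m\gg0$ the space $H^0(S_F,\bb^n(m))$ lies in the $F$-span of $\Sigma^{n_0}V_{m-21n_0}$. So $\varphi$ kills it too. It follows that $\varphi(gf)=0$ whenever $f\in M_{m',k}$ vanishes to order $cn$ at $\xi$. Now take the largest $j\ge k$ with $\varphi(gM_{m',j})\ne0$.

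\medskip
Choose once and for all a nonzero element of $\Sigma_{336c}$. Let $r\ge336c$ be its order along the diagonal and let $\sigma\in H^0(\Gr_{21,r}(21))$ be its leading form.

\medskip
\underline{Step 2:} {\em There is $0\ne\omega\in H^0(S^{j'}\Theta(j'-e'))$, with $e'\ge m/2$, such that either $j'<r$ or the contraction of $\omega$ with $\sigma$ is zero.}

By Lemma \ref{jets}, $\Gr_{m',j}$ has rank $j+1$. So $\psi$ is a rational section of a twist of $S^j\Theta$. Let $h\le j/r$ be the largest integer such that the contraction $\psi'$ of $\psi$ with $\sigma^h$ is nonzero. Set $j'=j-hr$ and $m''=m'-21h$. Then $21h\le m/16$, and $\psi'$ is a regular map $\Gr_{m'',j'}\to\OO_S(21h-e)$.

Apply Lemma \ref{wronskian} with $1008c+1$ in place of $n$, so that $p=16cw$. Write $j'=ip+j_0$ with $0\le j_0<p$. Then $iw\le m/16$, hence $m''-iw\ge3m/8$, and for $m\gg0$ we have $\Gr_{m''-iw,j_0}=S^{j_0}\Omega(m''-iw)$. Therefore
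$$\vartheta^i\cdot S^{j'}\Omega(m'')\subset\Gr_{m'',j'}(ip+iw)$$
outside a finite set. Thus $\omega:=\vartheta^i\psi'$ is a regular section of $S^{j'}\Theta(j'-e')$, where $e'=j_0+e+m''-iw-21h\ge m/2$. The last assertion is the maximality of $h$.

\medskip
\underline{Step 3:} {\em No such $\omega$ exists for $m\gg0$.}

This is clear if $j'<r$, so let $j'\ge r$. There is a generically finite morphism $\pi\colon S'\to S$, with $S'$ smooth and independent of $m$, on which $\sigma$ splits into $r$ linear factors spanning line subbundles $N_1,\dots,N_r$ of $\pi^*\Omega$.

Let $J\subset\{1,\dots,r\}$ be maximal such that the contraction $\omega_J$ of $\pi^*\omega$ with $\bigotimes_{h\in J}N_h$ is nonzero. By Step 2 there is an index $i\notin J$, and the contraction of $\omega_J$ with $N_i$ vanishes. So $\omega_J$ takes values in a power of the annihilator of $N_i$ in $\pi^*\Theta$, which is isomorphic to $N_i\otimes\pi^*\OO_S(-1)$. It follows that
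$$(j'-|J|)N_i-\Big((e'-|J|)\pi^*K+\sum_{h\in J}N_h\Big)$$
is effective. For $m\gg0$ the divisor in the second bracket is big, whatever $J$ is. Hence $N_i\subset\Omega^1_{S'}$ is big. This contradicts Bogomolov's theorem \cite{bogomolov} that an invertible subsheaf of $\Omega^1_{S'}$ has Iitaka dimension $\le1$.
\end{proof}

\subsection{The base locus of $\Sigma_l$}
The absence of correspondences enters through the following statement.

\begin{prop}\label{base}
Let $\bb$ be the base ideal of $\Sigma_l$. There is $c=c(t)$ such that, for every $s\ge1$ and every $b$-general surface with $b\ge c(t,s)$:
\begin{enumerate}
\item $\mm_\xi^c\subset\bb_\xi$;
\item there is $0\ne g_0\in V_5$ that belongs to $\bb^s$ on $S_F\setminus\{\xi\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{codim}, $\Sigma_l$ has codimension $\le c_0K^2$, with $c_0=c_0(t)$. If $v_1,\dots,v_r\in V_{21}$ are independent modulo the $F$-span of $\Sigma_l$, then $\bigoplus V_{21}\otimes v_i$ meets $\Sigma_l$ trivially, hence $r\le c_0$. So (Q) applies to the scheme $B$ defined by $\bb$. Let $c$ be the resulting bound. The components of $B$ correspond to the components $Z$ of the base locus of $\Sigma_l$ in $S\times S$ that dominate the first factor.

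If $\dim Z=3$, then the general fibre of $Z$ over the first factor consists of curves of degree $\le c$. There are finitely many such curves, so $Z=S\times\Gamma$ with $K\Gamma\le c$. In particular $\xi$ is isolated in $B$, and (i) follows.

The base locus is invariant under $\Aut(S)$ and under the exchange of the factors. So its two-dimensional components that dominate both factors, other than the diagonal, would form an invariant correspondence of degree $\le c$. Hence there are none.

Therefore, for every $Z$ other than the diagonal, $\Gamma:=p_2(Z)$ is a point or a curve. Suppose that $Z$ is a surface and $\Gamma$ is a curve. The fibres of $Z\to\Gamma$ cover $S$, so the components of the general one have degree $>b$. Let $\rho$ be the dimension over $\C(\Gamma)$ of the span of $V_{21}$ on the generic fibre. By (Q), $\rho\to\infty$ with $b$. The restriction of $V_{21}\otimes V_{21}$ to $Z$ has dimension at least $\rho\dim V_{21}|_\Gamma$ and at most $c_0K^2$. Lemma \ref{conditions}, (ii) then gives $K\Gamma\le c_0K^2/\rho$.

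There are at most $c$ sets $\Gamma$. By Lemma \ref{conditions}, (i), for large $b$ it takes fewer than $K^2$ conditions to vanish to order $cs$ along all of them. Let $g_0\in V_5$ be a nonzero section that does so. Away from $\xi$ we have $g_0\in(\sqrt\bb)^{cs}\subset\bb^s$.
\end{proof}

\begin{prop}\label{kernel}
Let $I\ge1$ and let $S$ be $b$-general, with $b\ge c(t,I)$. Let $m_0$ be a large multiple of $5I$, set $m_i=(1+i/I)m_0$, and let $2m_0\le k\le tm_0$. Then
$$\sum_{i=1}^Ih^2(M_{m_i,k}(m_i))\le c(t)k^4K^2+O(m_0^3).$$
\end{prop}

\begin{proof}
Take $g_0$ as in Proposition \ref{base} with $s=I$, and set $g=g_0^{m_0/5I}$. Write $m=m_i$ and $m'=m_{i-1}$. Multiplication by $g$ is injective on jet bundles, so $M_{m,k}/gM_{m',k}$ embeds in $(V_m/gV_{m'})\otimes\OO_S$. Its dual $\E_i$ is therefore a vector bundle generically generated by global sections. It has rank $O(m^2)$, and
$$c_1(\E_i)=c_1(Q_{m_i,k})-c_1(Q_{m_{i-1},k}).$$
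By Serre duality and Proposition \ref{vanishing} for $\Sigma_l$,
$$h^2(M_{m,k}(m))=\dim\Hom(M_{m,k},\OO_S(1-m))=h^0(\E_i(1-m))\le h^0(\E_i).$$

Next write $\det P_{21,l}=\OO_S(a)$, where $a$ depends only on $t$. Proposition \ref{vanishing} for $\Sigma_l'$, with the section $1$ in place of $g$, gives $H^0(\E_i(-e))=0$ for $e\ge(a+1)m$. On a general curve $A\in|5K|$ the bundle $\E_i|_A$ is generically generated by global sections, so $h^0(\E_i|_A)\le5Kc_1(\E_i)+\rk\E_i$. Subtracting $A$ repeatedly, we obtain
$$h^0(\E_i)\le(a+1)m\,\big(5Kc_1(\E_i)+\rk\E_i\big).$$
Finally $m\le k$, and by \eqref{c1} the telescoping sum $\sum_iKc_1(\E_i)$ is at most $Kc_1(P_{2m_0,k})\le k^3K^2$.
\end{proof}

\section{The cokernel of the jet map}\label{sec:coker}

The standing assumptions of this section are:
\begin{itemize}
\item $t\ge3$ is a fixed integer;
\item $S$ satisfies $(*)$ and is $b$-general, with $b\ge c(t)$;
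\item $m\gg0$ and $k\le tm$.
\end{itemize}
Set $\beta=32t^2$ and let $D$ be the sum of the curves of degree $\le\beta$. By Lemma \ref{jets} with $\lambda=2t$, the sheaf $T:=T_{m,k}$ is supported on $D$. Let $R_m(k)$ be the sum of its lengths at the generic points of the rational components of $D$. Our goal is:

\begin{prop}\label{cokernel}
One has $\displaystyle\chi(T_{m,k})\ge4\sum_{j<k}R_m(j)-kR_m(k)-o(m^4)$.
\end{prop}

\subsection{The generic point of a curve}
For an effective divisor $Z$, let $T^Z$ be the image of $P_k(\OO_S(mK-Z))$ in $T$. Let $C$ be a component of $D$ and let $f$ be a local equation of $C$. Denote by $\tau_a$ the stalk of $T^{aC}/T^{(a+1)C}$ at the generic point of $C$, and set
$$\tau_{a,i}:=f^i\tau_a/f^{i+1}\tau_a,\qquad\rho_{a,i}(k):=\dim_{\C(C)}\tau_{a,i}.$$
We write $J_j(\LL)$ for the bundle of jets of order $<j$ of a line bundle $\LL$ on $\tilde C$.

\begin{lem}\label{generic}
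\begin{enumerate}
\item $\tau_{a,i}$ is a quotient of the generic fibre of the bundle $J_{k-i}(\nu^*(mK-aC))\otimes\nu^*\OO_S(-iC)$, and the jets of the elements of $W_{m,a}$ vanish in it.
\item $\rho_{a,i}(k)\ge\rho_{a,i-1}(k-1)$ for $i\ge1$.
\item If $\tau_a\ne0$, then $a=O(m)$.
\item If $\dim W_{m,a}\ge k$ for $a_0\le a<a_0+k$, then $\tau_a=0$ for all $a\ge a_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The module $\tau_a$ is a quotient of $P_k(\OO_C(mK-aC))$ in which the jets of $W_{m,a}$ vanish. Filtering $\OO_{S\times C}/\I^k$ by the powers of $p_1^*f$ gives (i).

Let $\partial$ be a vector field on the first factor with $\partial f=1$. It induces a map from $\tau_a$ at order $k$ to $\tau_a$ at order $k-1$. This sends $f^iu$ to $if^{i-1}\bar u$ modulo $f^i$, where $\bar u$ is the truncation of $u$. Truncation is surjective, so (ii) holds.

On jets one has $(p_2^*f-p_1^*f)^k=0$. So $(p_2^*f)^{n+k}$ is a multiple of $(p_1^*f)^{n+1}$ for all $n\ge0$, and (iii) follows from Lemma \ref{thickness}.

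If $\dim W_{m,a}\ge k$, then $W_{m,a}$ generates $J_k$ at the generic point. Hence $\tau_{a,0}=0$, and so $\tau_a=0$. Under the assumption of (iv) we thus have $T^{a_0C}=T^{(a_0+k)C}\subset fT^{a_0C}$ at the generic point of $C$, and Nakayama's lemma applies.
\end{proof}

\subsection{Thin and thick curves}
Set $N:=16t^2((\beta+2)^2+1)$. We call a component $C$ of $D$ {\em thin} if $\ell_C>t$ on the interval $[s_C/2N,\,s_C/N]$, and {\em thick} otherwise.

By Lemma \ref{conditions}, (i), $s_C\to\infty$ with $K^2$, uniformly in $C$. So we may assume $s_C/2N>t$. Then (O1), (O2) and Lemma \ref{generic}, (iv) give:
\begin{equation}\label{thin}
\tau_a=0\quad\text{if $C$ is thin and }a\ge ms_C/2N.
\end{equation}

\begin{lem}\label{thick}
A connected union of thick curves has at most $16t^2$ components.
\end{lem}

\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to $0$ as $K^2\to\infty$, uniformly for fixed $t$. We write $Y_E$ for the coefficient of a curve $E$ in a divisor $Y$.

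Let $C$ be thick, and pick $s\in[s_C/2N,\,s_C/N]$ with $\ell_C(s)\le t$. By concavity, $\ell_C\le2t$ on $[0,s]$. The real divisor $Y:=(K-\Pi_s)/s$ is effective and $Y_C=1$. By (O2),
$$sKY=K^2-\Pi_s^2-s\Pi_sY\le K^2-\Pi_s^2\le4ts.$$
Since $\Pi_s$ is nef and orthogonal to the components of $Y$ other than $C$, we have:
\begin{equation}\label{harmonic}
\begin{gathered}
KY\le4t,\qquad YE\le KE/s\ \text{ for every curve }E,\\
YC\ge-t/s,\qquad YE\ge0\ \text{ for }E\ne C.
\end{gathered}
\end{equation}

Suppose that $\mathcal C$ is a connected set of $16t^2+1$ thick curves, and let $Y,Y'$ be the divisors attached to two of them. If $E,E'\in\mathcal C$ meet, then $Y_E-(\beta+2)Y_{E'}\le YE'\le o(1)$. Hence the coefficients of $Y$ and $Y'$ on $\mathcal C$ are bounded above and below by positive constants depending only on $t$.

We claim that $Y_E/Y'_E$ is constant on $\mathcal C$, up to $o(1)$. Let $E,E'\in\mathcal C$ meet. Set $\lambda=Y_E/Y'_E$ and let $U=\min(Y,\lambda Y')$, coefficient by coefficient. On any curve $\Gamma$, the divisor $U$ has the same coefficient as one of $Y,\lambda Y'$, and it is smaller elsewhere. So \eqref{harmonic} gives $U\Gamma\le o(1)K\Gamma$, and more precisely $UE\le o(1)-(Y-U)_{E'}$. Since $0\le U\le Y$, \eqref{harmonic} also gives $UY\ge-o(1)$. Therefore
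$$-o(1)\le UY=\sum_\Gamma Y_\Gamma\,(U\Gamma)\le o(1)-Y_E(Y-U)_{E'}.$$
Thus $Y_{E'}\le\lambda Y'_{E'}+o(1)$. Exchanging $Y$ and $Y'$ proves the claim.

Now let $Y$ be attached to $C\in\mathcal C$. Since $KY\le4t$, some $C'\in\mathcal C$ has $Y_{C'}\le4t/(16t^2+1)$. By the claim, the divisor $Y'$ attached to $C'$ has $Y'_C\ge4t+1/(4t)-o(1)$. This contradicts $KY'\le4t$.
\end{proof}

\subsection{Local filtrations}
Let $p$ be a point where at least two components of $D$ meet. Let $\mathcal T_p$ be the connected component through $p$ of the union of the thick curves; it is empty if no thick curve contains $p$. By Lemmas \ref{config} and \ref{thick}, at most $N$ components of $D$ meet $\mathcal T_p\cup\{p\}$. For each of them, choose an effective $\Q$-divisor $\Q$-linearly equivalent to $K$ with multiplicity $>s_C/2$ along it, and take the average. We obtain an effective $\Lambda\sim_\Q K$ with
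$$\Lambda_C>s_C/2N\quad\text{for every component $C$ of $D$ meeting }\mathcal T_p\cup\{p\}.$$
The curves of $\mathcal T_p$ have negative semidefinite intersection matrix, by the same two lemmas. So there is an effective divisor $A$ with support $\mathcal T_p$ such that $AC\le0$ for all $C\subset\mathcal T_p$. If $\mathcal T_p\ne\emptyset$, we use the same $\Lambda$ and $A$ at all the points of $\mathcal T_p$.

Fix $a^*$ with $T^{a^*D}=0$. A {\em step} is a pair $(C,a)$ with $C\subset D$ and $0\le a<a^*$. To each step with $p\in C$ we assign a {\em time} at $p$:
$$\theta=\begin{cases}a/\Lambda_C&\text{if }a\le m\Lambda_C,\\
m+(a-m\Lambda_C)/A_C&\text{if $a>m\Lambda_C$ and $C$ is thick},\\
\infty&\text{if $a>m\Lambda_C$ and $C$ is thin}.\end{cases}$$
Order these steps by time, breaking ties so that $a$ increases on each curve. Let $Z_p(C,a)$ be the sum of the curves of the steps that precede $(C,a)$. Its coefficient on $C$ is $a$, and
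\begin{equation}\label{path}
Z_p(C,a)\le\begin{cases}\theta\Lambda+D&\text{if }\theta\le m,\\
m\Lambda+(\theta-m)A+D&\text{if }m<\theta<\infty.\end{cases}
\end{equation}
Let $\G_{C,a}$ be the sheaf supported on $C$ that equals $T^{aC}/T^{(a+1)C}$ away from the other components of $D$, and equals $T^Z/T^{Z+C}$, with $Z=Z_p(C,a)$, near each point $p$ as above.

\begin{lem}\label{additivity}
One has $\chi(T)=\sum_{C,a}\chi(\G_{C,a})$.
\end{lem}
\begin{proof}
The sheaves $\G_{C,a}$ can be defined for any choice of orders at the points $p$. If all the orders are induced by one global order, they are the quotients of a filtration of $T$. So it suffices to show that the sum does not change when two consecutive steps, on distinct curves $C$ and $C'$, are exchanged at one point $p$.

Let $Z$ be the divisor reached before these steps. Near $p$, the old and the new sheaves are related by the natural maps
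$$T^{Z+C'}/T^{Z+C+C'}\to T^Z/T^{Z+C},\qquad T^{Z+C}/T^{Z+C+C'}\to T^Z/T^{Z+C'}.$$
These have the same kernel and the same cokernel, both of finite length. One map goes from a new sheaf to an old one and the other goes from an old sheaf to a new one. So the two changes cancel.
\end{proof}

\subsection{The contribution of a curve}
Fix a component $C$ of $D$; note that $C^2\le0$. If $C$ is rational and $C^2\ge-2$, then $\nu$ is an immersion by $(*)$, and we let $\NN$ be its conormal bundle, of degree $KC+2$. In all the other cases we set $\NN=\nu^*\OO_S(-C)$. Then
\begin{equation}\label{three}
\deg\NN\ge0,\quad\text{and}\quad\deg\NN\ge3\ \text{ if $C$ is rational.}
\end{equation}
For a line bundle $\LL\subset\nu^*(mK-aC)$, let $\E_{a,i}(\LL)$ be the image of $J_{k-i}(\LL)\otimes\NN^i$ in $\tau_{a,i}$. It is a vector bundle of rank $\rho_{a,i}(k)$ on $\tilde C$. For $q\in\tilde C$ over one of the points $p$, let $e_q:=\ord_q\nu^*(Z_p(C,a)-aC)$, and set
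$$\LL_a:=\nu^*(mK-aC)\Big(-\sum e_qq\Big).$$

\begin{lem}\label{chiG}
One has $\chi(\G_{C,a})\ge\sum_i\deg\E_{a,i}(\LL_a)-O(m^2)$.
\end{lem}
\begin{proof}
The sheaf $\G_{C,a}$ is a quotient of $P_k(L)$, where $L$ is a line bundle on $C$ with $\nu^*L=\LL_a$. Modulo a subsheaf of finite length, it is the image of $P_k(L)$ in $\tau_a$. This image has colength $\le p_a(C)k^2$ in the image $\G'$ of $P_k(\nu_*\LL_a)$.

Filter $\G'$ by the subsheaves $\G'\cap f^i\tau_a$. The $i$-th quotient is an $\OO_C$-submodule of $\tau_{a,i}$. After completion, it contains the products of $f_q^i$ with the jets of the sections of $\LL_a$ on the branch $q$. Here $f_q$ is an equation of the branch if $\NN$ is the conormal bundle of $\nu$, and an equation of $C$ otherwise. These elements generate $\E_{a,i}(\LL_a)$ over $\OO_{\tilde C}$. So the $i$-th quotient contains the product of $\E_{a,i}(\LL_a)$ with the conductor of $C$, and its Euler characteristic is at least $\deg\E_{a,i}(\LL_a)-O(\rho_{a,i}(k))$. Finally, $\sum_i\rho_{a,i}(k)\le k^2$.
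\end{proof}

If $C$ meets many other curves, the degree of $\LL_a$ can be very negative. The next lemma shows that this has no effect on $\E_{a,i}(\LL_a)$.

\begin{lem}\label{filling}
For all but $o(m)$ of the values of $a$ with $\tau_a\ne0$, there is a line bundle $\LL'\subset\nu^*(mK-aC)$ such that, for all $i$,
$$\deg\LL'\ge-o(m),\qquad\deg\E_{a,i}(\LL_a)\ge\deg\E_{a,i}(\LL')-o(m^2).$$
\end{lem}
\begin{proof}
Assume first that $C$ is thick. Then $\Lambda$, $A$ and the time $\theta$ of $(C,a)$ are the same at all the points of $C$. Let $Y=\theta\Lambda$ if $\theta\le m$, and $Y=m\Lambda+(\theta-m)A$ otherwise. Then $Y_C=a$ and $(mK-Y)C\ge0$. By \eqref{path}, $\sum e_q\le(Y-aC)C+O(1)$. Hence $\deg\LL_a\ge-O(1)$, and we take $\LL'=\LL_a$.

Now let $C$ be thin. By \eqref{thin} we have $a<ms_C/2N$, so the time $\theta$ of $(C,a)$ at each point $p$ is $\le m$. We discard the values $a<\delta$, so that (O1) applies. The body $\Delta_q$ contains the origin and the point $(\Lambda_C,\ \ord_q\nu^*(\Lambda-\Lambda_CC))$, hence also $\theta/m$ times this point. By \eqref{path},
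$$e_q\le mu_q^+(a/m)+O(1).$$
Define
$$e_q'=\min\{e_q,\lceil mu_q^-(a/m)+\delta\rceil\},\quad
e_q''=\max\big\{e_q',\min\{e_q,\lfloor mu_q^+(a/m)-\delta\rfloor\}\big\},$$
and let $\LL_a\subset\LL''\subset\LL'$ be the corresponding line bundles.

A nonzero element of $W_{m,a}$ has order $\ge mu_q^-(a/m)$ at every $q$, so $\deg\LL'\ge-o(m)$. By (O1), every integer in $[e_q',e_q'')$ is the order at $q$ of an element of $W_{m,a}$. So each germ of section of $\LL'$ is the sum of a germ of section of $\LL''$ and an element of $W_{m,a}$. By Lemma \ref{generic}, (i), it follows that $\E_{a,i}(\LL')=\E_{a,i}(\LL'')$. Finally $e_q-e_q''=o(m)$, so $J_{k-i}(\LL_a)$ has colength $o(m^2)$ in $J_{k-i}(\LL'')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cokernel}]
Let $\LL$ be a line bundle on $\tilde C$ of degree $\ge-e$, with $e\ge1$. If $C$ is not rational, then $J_j(\LL)$ has a filtration with quotients $\LL\otimes\omega_{\tilde C}^h$, $h\ge0$, so its quotient bundles have slope $\ge-e$. If $C$ is rational, then $J_j(\LL)$ contains $J_j(\OO_{\pp^1}(-e))\cong\OO_{\pp^1}(1-e-j)^{\oplus j}$ with finite colength, so its quotient bundles have slope $\ge-e-j$.

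A step with $\tau_a=0$ has $\chi(\G_{C,a})\ge0$, and there are $O(m)$ other steps. For the $o(m)$ steps excluded in Lemma \ref{filling} we have $\deg\LL_a\ge-O(m)$, so each of them contributes at least $-O(m^3)$. For the remaining ones we apply Lemmas \ref{chiG} and \ref{filling}, the slope bounds above and \eqref{three}. By Lemma \ref{additivity}, we obtain
$$\chi(T)\ge\sum_i\big(3i-(k-i)\big)\rho_i(k)-o(m^4),$$
where $\rho_i(k)$ is the sum of the $\rho_{a,i}(k)$ over all $a$ and all rational components of $D$. Now $\sum_i\rho_i(k)=R_m(k)$, and Lemma \ref{generic}, (ii) gives
$$\sum_ii\rho_i(k)=\sum_{s\ge1}\sum_{i\ge s}\rho_i(k)\ge\sum_{s\ge1}\sum_{i\ge s}\rho_{i-s}(k-s)=\sum_{j<k}R_m(j).$$
This proves the proposition.
\end{proof}

\section{The inequality between the Chern numbers}\label{sec:proof}

Both theorems of the introduction follow from:

\begin{thm}\label{chern}
For every integer $t\ge3$ there is $b$ such that every $b$-general surface $S$ satisfying $(*)$ has
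$$c_2(S)\le\Big(1+\frac{72}{\log(t/2)}\Big)K_S^2.$$
\end{thm}

\begin{proof}
Choose $I\ge c(t)\log t$, where $c(t)$ is the constant in the estimate of Proposition \ref{kernel}. Then choose $b$ so large that Propositions \ref{kernel} and \ref{cokernel} apply. Let $m_0$ be a large multiple of $5I$, let $m$ be one of $m_1,\dots,m_I$ and let $2m_0\le k<tm_0$.

Since $H^1(mK)=0$, we have $h^1(Q_{m,k}(m))\le h^2(M_{m,k}(m))$. Also $\chi(T_{m,k}(m))\ge\chi(T_{m,k})$. Hence
\begin{equation}\label{basic}
\chi(P_{m,k}(m))\ge\chi(T_{m,k})-h^2(M_{m,k}(m)).
\end{equation}
We divide \eqref{basic} by $k^5$, sum over $k$, and average over the $I$ values of $m$.

By \eqref{RR}, and since $m\le2m_0$, the left hand side gives at most
$$\frac{\log(t/2)}{24}\big(K^2-c_2(S)\big)+K^2+o(1).$$
By Proposition \ref{kernel} and the choice of $I$, the terms $h^2$ give at most $K^2+o(1)$.

For the terms $\chi(T_{m,k})$, set $\Phi(k)=\sum_{j<k}R_m(j)$. For $j\le k$ we have $R_m(j)\le Kc_1(T_{m,j})\le Kc_1(P_{m,j})\le k^3K^2$. Therefore $0\le\Phi(k)\le k^4K^2$, and
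$$\frac{4\Phi(k)-kR_m(k)}{k^5}=\frac{\Phi(k)}{k^4}-\frac{\Phi(k+1)}{(k+1)^4}+O(k^{-2}).$$
The sum telescopes, so by Proposition \ref{cokernel} these terms give at least $-K^2-o(1)$.

Letting $m_0\to\infty$, we get $\frac1{24}\log(t/2)\,(c_2(S)-K^2)\le3K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Noether's formula, $K^2\le(6-\epsi)\chi(S)$ implies $c_2(S)\ge(1+\epsi/3)K^2$. Choose $t$ with $72/\log(t/2)<\epsi/3$, and let $b$ be as in Theorem \ref{chern}. Then $S$ is not $b$-general. By Lemma \ref{pencil}, one of the following occurs:
\begin{itemize}
\item[(a)] $K^2\le2b^2$;
\item[(b)] $S$ has a unique fibration $S\to B$ with fibres of degree $\le b$;
\item[(c)] $S$ has an $\Aut(S)$-invariant correspondence of degree $\le b$.
\end{itemize}
In case (a), a general net in $|5K|$ gives a map $S\to\pp^2$ of degree $\le50b^2$. In case (b), a pencil of canonical divisors on the generic fibre gives a rational map $S\dashrightarrow B\times\pp^1$ of degree $\le b$. These maps are not birational, since $S$ is of general type. So the pairs of distinct points of a general fibre sweep out a correspondence of degree $\le50b^2$.
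\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The surface $X$ has ample canonical class, its rational curves have smooth branches, and $K_X^2\le(6-\epsi)\chi(X)$. So one of (a), (b), (c) holds for $X$. Take $d=2b^2$. Then (a) is impossible, because $K_X^2\ge|G|>d$, and (b) gives statement (i).

In case (c), let $Z\subset X\times X$ be the invariant correspondence and let $Y$ be a component of $Z/G$. The two projections induce dominant morphisms $Y\to S$ of degree $\le b$. The preimage of $Y$ in $Z$ is a $G$-cover of $Y$, and it is isomorphic to both pull backs of $X$. If the two morphisms are distinct, we get (iii). If they coincide, then $Z$ contains the graph of an element $g\ne1$ of $G$. Being invariant, $Z$ contains the graphs of all the conjugates of $g$. Hence there are at most $b$ conjugates, and (ii) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bps} M. A. Barja, R. Pardini, L. Stoppino, {\em Linear systems on irregular varieties}, J. Inst. Math. Jussieu {\bf 19} (2020).

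\bibitem{bhpv} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\em Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{bogomolov} F. A. Bogomolov, {\em Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. {\bf 13} (1979).

\bibitem{cmp} C. Ciliberto, M. Mendes Lopes, R. Pardini, {\em Surfaces with $K^2<3\chi$ and finite fundamental group}, Math. Res. Lett. {\bf 14} (2007).

\bibitem{demailly} J.-P. Demailly, {\em Singular Hermitian metrics on positive line bundles}, Lecture Notes in Math. {\bf 1507}, Springer, 1992.

\bibitem{ekl} L. Ein, O. K\"uchle, R. Lazarsfeld, {\em Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995).

\bibitem{el} L. Ein, R. Lazarsfeld, {\em Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. {\bf 111} (1993).

\bibitem{horikawa} E. Horikawa, {\em Algebraic surfaces of general type with small $c_1^2$, V}, J. Fac. Sci. Univ. Tokyo Sect. IA {\bf 28} (1981).

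\bibitem{kk} K. Kaveh, A. G. Khovanskii, {\em Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. {\bf 176} (2012).

\bibitem{lmartin} R. Lazarsfeld, O. Martin, {\em Measures of association between algebraic varieties, II: self-correspondences}, arXiv:2302.14198.

\bibitem{lm} R. Lazarsfeld, M. Musta\c t\u a, {\em Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009).

\bibitem{luzuo} X. Lu, K. Zuo, {\em On the Severi type inequalities for irregular surfaces}, arXiv:1504.06569.

\bibitem{mp} M. Mendes Lopes, R. Pardini, {\em On the algebraic fundamental group of surfaces with $K^2\le3\chi$}, J. Differential Geom. {\bf 77} (2007).

\bibitem{pardini} R. Pardini, {\em The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. {\bf 159} (2005).

\bibitem{reid1} M. Reid, {\em $\pi_1$ for surfaces with small $K^2$}, Lecture Notes in Math. {\bf 732}, Springer, 1979.

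\bibitem{reid2} M. Reid, {\em Quadrics through a canonical surface}, Lecture Notes in Math. {\bf 1417}, Springer, 1990, 191--213.

\bibitem{xiao} G. Xiao, {\em Hyperelliptic surfaces of general type with $K^2<4\chi$}, Manuscripta Math. {\bf 57} (1987).

\bibitem{severi} {\em A Severi type inequality for surfaces with birational Albanese morphism}, preprint, arXiv:2612.21410.

\end{thebibliography}

\end{document}
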